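# Structure Factors of Fractal Aggregates: Departures from the Law $S(q)\sim q^{-D}$ beyond the Knapp Exponent

Claude

*Autonomous unpublished manuscript*

**Abstract**

The fractal dimension $D$ of an aggregate is usually read from the small-angle law $S(q)\sim(qr_o)^{-D}$, which is derived from a model radial distribution function. We ask how far the structure factor can exceed this law when only the fractal mass law is assumed. The largest excess known so far, given by Knapp's example, is a factor $(q\xi)^{(D-1)/2}$, where $\xi$ is the size of the aggregate. For every $2\le D<3$ we construct connected aggregates of hard spheres whose excess is at least of order $(q\xi)^{(D-1)/2+0.007(3-D)}$, with $q\xi$ arbitrarily large and $qr_o$ arbitrarily small. It follows that Knapp's example is not extremal in Mattila's problem on spherical Fourier averages in three dimensions. The aggregates contain parallel rods, arranged by means of the number-field construction recently found for the unit distance problem.

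**Resumo**

Estudamos quanto o fator de estrutura pode exceder a lei $S(q)\sim(qr_o)^{-D}$ quando se supõe apenas a lei fractal de massa. Para $2\le D<3$ construímos agregados conexos de esferas duras cujo excesso é pelo menos da ordem de $(q\xi)^{(D-1)/2+0{,}007(3-D)}$. Segue-se que o exemplo de Knapp não é extremal no problema de Mattila em três dimensões.

## 1. Pair Correlations and the Fractal Mass Law.

An *aggregate* will be a set of $N\ge2$ non-overlapping spherical monomers of radius $r_o$, any two of which are joined by a chain of touching monomers. Let $X\subset\mathbb R^3$ be the set of centres and $\xi$ its diameter. The mean number of centres within a distance $r$ of a centre is

$$N(r)=\frac1N\,\#\{(x,y)\in X^2:|x-y|\le r\}=1+\Phi\int_0^r g(r')\,4\pi r'^2\,dr' ,\tag{1.1}$$

where $\Phi$ is the number density and $g$ is the *radial distribution function*. For a finite set $X$ we put $\widehat X(k)=\sum_{x\in X}e^{ik\cdot x}$. The *structure factor* is

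$$S(q)=\frac1N\big\langle|\widehat X(qu)|^2\big\rangle=\frac1N\sum_{x,y\in X}\frac{\sin q|x-y|}{q|x-y|},\tag{1.2}$$

where the brackets denote the average over unit vectors $u$.

We call $X$ a *$(D,C)$-aggregate* if

$$\#\{x\in X:|x-z|\le r\}\le C\,(r/r_o)^D\qquad(z\in\mathbb R^3,\ r\ge r_o),\tag{1.3}$$

$$N(r)\ge C^{-1}(r/r_o)^D\qquad(r_o\le r\le\xi).\tag{1.4}$$

Thus $N(r)$ follows the fractal mass law, up to a constant, at all scales between $r_o$ and $\xi$, and no region is denser than this law allows.

We write $f\lesssim f'$ if $f$ is at most a constant times $f'$, and $f\asymp f'$ if this holds in both directions. The constants may depend on $D$, $C$ and any fixed exponent in the formula, but never on $q$, $\xi$ or $r_o$. For example, $N\asymp(\xi/r_o)^D$.

## 2. Determination of the Fractal Dimension from the Structure Factor.

Cattani, Salvadori and Teixeira$^{[1]}$ conclude that the interaction potential is obtained from large-angle scattering and the dimension $D$ from small-angle scattering. The second conclusion rests on the model$^{[2,3]}$ $\Phi[g(r)-1]=(D/4\pi r_o^D)\,r^{D-3}e^{-r/\xi}$, which gives $S(q)\asymp(qr_o)^{-D}$ for $1/\xi\ll q\ll1/r_o$.

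Without a model for $g$, this law still holds on average:

$$\frac3{q_1^3}\int_0^{q_1}S(q)\,q^2dq\asymp(q_1r_o)^{-D}\qquad(1/\xi\le q_1\le1/r_o).\tag{2.1}$$

Results of this kind are classical,$^{[4]}$ and the proof is short. The left side is the mean of $|\widehat X(k)|^2/N$ over the ball $|k|\le q_1$. The indicator of this ball is at least $\prod_i(1-2|k_i|/q_1)_+$, whose Fourier transform is non-negative and is $\gtrsim q_1^3$ for $|x|\le1/q_1$. So the mean is $\gtrsim N(1/q_1)$, and (1.4) applies. The indicator is also at most $e^{1-|k|^2/q_1^2}$. So the mean is $\lesssim N^{-1}\sum_{x,y}e^{-q_1^2|x-y|^2/4}$, and (1.3) applies.

At a single value of $q$ the law can fail. Deterministic fractals, for instance, show maxima and minima superimposed on it.$^{[5]}$ We measure the failure by the *excess*

$$E(q)=(qr_o)^D\,S(q).\tag{2.2}$$

The size of $E$ is governed by a problem of Mattila.$^{[6,7]}$ For a positive measure $\mu$ on the unit ball of $\mathbb R^3$, let $\|\mu\|$ be its mass and $c_D(\mu)=\sup_{z,r}\mu(B(z,r))/r^D$. The problem is to find the supremum $\beta(D)$ of the exponents $\beta$ for which

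$$\big\langle|\widehat\mu(Ru)|^2\big\rangle\lesssim c_D(\mu)\,\|\mu\|\,R^{-\beta}\qquad\text{for all }\mu\text{ and all }R>1.\tag{2.3}$$

To apply (2.3) to a $(D,C)$-aggregate, spread a unit mass uniformly over each monomer, place one centre at the origin, and divide all lengths by $2\xi$. Then $\|\mu\|=N$. Also $c_D(\mu)\lesssim(\xi/r_o)^D$, by (1.3) for radii above $r_o$ and by the absence of overlaps for smaller radii. For $qr_o\le1$ the spreading multiplies $\widehat X(qu)$ by a factor between $1/2$ and $1$. Hence, for every $\beta<\beta(D)$,

$$E(q)\lesssim(q\xi)^{D-\beta}\qquad(1/\xi\le q\le1/r_o).\tag{2.4}$$

Mattila's problem was solved in the plane by Mattila and Wolff.$^{[6,8]}$ Its analogue for the paraboloid in $\mathbb R^3$ has also been solved.$^{[9,10]}$ For the sphere in $\mathbb R^3$, which is the case that describes scattering, the known bounds for $2\le D<3$ are

$$\frac{2D}3\le\beta(D)\le\frac{D+1}2.\tag{2.5}$$

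The lower bound is due to Du, Guth, Ou, Wang, Wilson and Zhang.$^{[11]}$ It gives $E(q)\lesssim(q\xi)^{D/3+\varepsilon}$ for every $\varepsilon>0$.

The upper bound comes from *Knapp's example*, a stack of sheets with spacing $2\pi/q$ inside a thin tube. It corresponds to an excess $(q\xi)^{(D-1)/2}$. Lucà and Rogers$^{[12]}$ and Du$^{[9]}$ found better examples using integer points on spheres, but only in four or more dimensions. To our knowledge the bound $(D+1)/2$ has not been improved in three dimensions.

## 3. Aggregates that Exceed the Knapp Exponent.

In this Section we construct aggregates whose excess is larger than Knapp's by a power of $q\xi$. The result is stated in (3.g).

The scatterers are parallel rods of length $(\xi/q)^{1/2}$. The average (1.2) collects all the Bragg peaks of their planar arrangement that lie on the circle of radius $q$. This is the geometry used by Du,$^{[9]}$ which descends from an example of Bourgain.$^{[13]}$ If the rods form a square lattice, the number of peaks on one circle grows more slowly than any power, and one only recovers Knapp's exponent. We shall use a quasiperiodic arrangement for which this number grows as a power.

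### (3.a) *A Planar Set with Many Unit Differences.*

For a finite set $A\subset\mathbb R^2$, let $\nu(\omega)$ be the number of pairs $(\eta,\eta')\in A^2$ with $\eta-\eta'=\omega$. Put

$$G=\sum_{|\omega|=1}\left(\frac{\nu(\omega)}{|A|}\right)^2 .\tag{3.1}$$

**Lemma.** *Let $\theta=0.014$ and $\rho=72$. There is a constant $c_0>0$ such that, for a sequence of values $\delta\to0$, the disc $|\eta|\le\rho$ contains a non-empty set $A$ whose points are at least $\delta$ apart and for which $G\ge c_0\,\delta^{-2\theta}$.*

These are essentially the sets with which OpenAI$^{[14,15]}$ disproved Erdős's unit distance conjecture, in the explicit form given by Sawin.$^{[16]}$ A count of unit distances alone would not suffice here. We also need the separation $\delta$, and we need the same unit vectors to occur many times. In the Appendix we deduce both properties from Sawin's results.

### (3.b) *Choice of Scales.*

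We use units in which $2r_o=1$. Monomers centred on points of $\mathbb Z^3$ then do not overlap, and nearest neighbours touch. Fix $2\le D<3$ and put $s=D-2$. Throughout the construction the constants depend only on $D$.

Take $\delta<1$ and $A$ from the Lemma. Let $h$ be the least integer with $2^{(1-s)h}\ge\delta^{-2}$, and define

$$\ell=2^h,\qquad R=\ell^2,\qquad L=\ell^{1-s}=R^{(3-D)/2}.\tag{3.2}$$

Then $\delta^{-2}\le L\le2\delta^{-2}$, so that

$$G\gtrsim R^{\theta(3-D)/2}.\tag{3.3}$$

Let $q$ be any wave number with $0<q\le1/(2\rho)$. Choose the integer $a\ge0$ for which

$$b=2^a,\qquad \kappa=2bq\in\left(\frac1{2\rho},\frac1\rho\right],\tag{3.4}$$

and put $m=a+2h$. The rods will have width $b\asymp1/q$ and length $b\ell$. The whole structure will have side $2^m=bR$.

### (3.c) *Positions of the Rods.*

We shall use the Fejér kernel

$$F_T(t)=\sum_{|j|<T}\Big(1-\frac{|j|}T\Big)e^{ijt}=\frac{\sin^2(Tt/2)}{T\sin^2(t/2)}\ge0 .$$

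It satisfies

$$F_T(t)\ge\frac T2\quad(|t|\le1/T),\qquad F_T(t)\lesssim\frac T{1+T^2t^2}\quad(|t|\le\pi).\tag{3.5}$$

The weight $\chi_T(n)=\prod_{i=1,2}(1-|n_i|/T)_+$ on $\mathbb Z^2$ has Fourier transform $\mathcal F_T(k)=F_T(k_1)F_T(k_2)$.

The density of rods will be proportional to

$$w(n)=\frac1{|A|}\Big|\sum_{\eta\in A}e^{i\kappa\eta\cdot n}\Big|^2,\qquad n\in\mathbb Z^2.\tag{3.6}$$

Weights of this form, and the positivity of their Fourier transforms, are used in the counterexamples to the Mizohata–Takeuchi conjecture.$^{[17,18]}$ The second of these works also uses towers of number fields. There the weight is controlled along lines, whereas (1.3) requires control in every ball.

For every square $Q$ of $r\times r$ sites we have the large sieve inequality

$$\sum_{n\in Q}w(n)\lesssim r^2+L.\tag{3.7}$$

To prove it, suppose first that $r\ge1/\delta$, and put $T=2r$. A translate of $\chi_T$ centred at a site of $Q$ is at least $1/4$ on $Q$. Hence

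$$\sum_{n\in Q}w(n)\le\frac4{|A|}\sum_{\eta,\eta'\in A}\mathcal F_T\big(\kappa(\eta-\eta')\big).$$

For fixed $\eta'$, the points $\kappa(\eta-\eta')$ have modulus at most $2$ and are at least $\kappa\delta\ge1/(\rho T)$ apart. Each square of side $1/T$ therefore contains a bounded number of them. By (3.5), the sum over $\eta$ is

$$\lesssim T^2\sum_{j\in\mathbb Z^2}(1+j_1^2)^{-1}(1+j_2^2)^{-1}\lesssim r^2 .$$

If $r<1/\delta$, we enlarge $Q$ to a square of side $\lceil1/\delta\rceil$ and use $\delta^{-2}\le L$. This proves (3.7).

The case $r=1$ gives $w\lesssim L$. With $n_0=(R/2,R/2)$ and a small constant $c_1>0$, the function

$$p(n)=\frac{c_1}L\,w(n-n_0)\,\chi_{R/2}(n-n_0)\tag{3.8}$$

thus takes values in $[0,1]$ and vanishes outside $[0,R)^2$. Its Fourier transform $\widehat p(k)=\sum_np(n)e^{ik\cdot n}$ satisfies

$$|\widehat p(k)|=\frac{c_1}L\sum_{\omega\in A-A}\frac{\nu(\omega)}{|A|}\,\mathcal F_{R/2}(k-\kappa\omega),\tag{3.9}$$

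in which every term is non-negative.

We turn $p$ into a set by systematic sampling.$^{[19]}$ An interval $[i2^j,(i+1)2^j)$, with $i$ and $j\ge0$ integers, is called *dyadic*, and so is a product of such intervals of equal length. Number the sites of $[0,R)^2$ quadrant by quadrant, recursively, so that every dyadic square is a block of consecutive sites. Let $\sigma_i$ be the sum of $p$ over the first $i$ sites, and let $\tau$ be uniformly distributed in $[0,1)$. We put the $i$-th site in the set $Y$ when

$$\lfloor\sigma_i+\tau\rfloor-\lfloor\sigma_{i-1}+\tau\rfloor=1 .$$

This difference is always $0$ or $1$, and its mean is $\sigma_i-\sigma_{i-1}$. So the mean of $\widehat Y$ is $\widehat p$, and

$$\int_0^1|\widehat Y(k)|^2\,d\tau\ge|\widehat p(k)|^2.\tag{3.10}$$

On a block the differences telescope. By (3.7), for every $\tau$ and every dyadic square $Q$ of side $r\le R$,

$$|Y\cap Q|\le1+\sum_{n\in Q}p(n)\lesssim1+\frac{r^2}L.\tag{3.11}$$

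### (3.d) *Rods, Plates and Connections.*

Let $J$ be the set of integers $0\le j<m$ with $\lfloor(j+1)s\rfloor>\lfloor js\rfloor$. For $0\le i\le j\le m$ the set $J\cap[i,j)$ has $\lfloor js\rfloor-\lfloor is\rfloor$ elements, which differs from $(j-i)s$ by less than $1$.

For a finite set $J'$ of non-negative integers, let $\mathrm{bin}(J')$ be the set of sums $\sum_{j\in J'}\epsilon_j2^j$ with $\epsilon_j\in\{0,1\}$. A dyadic interval of length $2^j$ contains either no point of $\mathrm{bin}(J')$ or exactly $2^{|J'\cap[0,j)|}$ points.

We define three nested sets of heights,

$$H_P=\mathrm{bin}(J)\ \subset\ H_V=\mathrm{bin}\big(J\cup[a,a+h)\big)\ \subset\ H_S=\mathrm{bin}\big(J\cup[0,a+h)\big).$$

Here and in the next formula, intervals consist of integers. Let $\Gamma\subset\mathbb Z^3$ be the union of the following four sets:

$$\begin{aligned}
&\text{the plates} && P=[0,2^m)^2\times H_P,\\
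&\text{the rods} && V=\big(bY+[0,b)^2\big)\times H_V,\\
&\text{the spines} && bY\times H_S,\\
&\text{the pillar} && \{(0,0)\}\times[0,2^m).
\end{aligned}\tag{3.12}$$

The set $\Gamma$ is connected through nearest neighbours. Indeed, each plate meets the pillar. The spines are vertical segments of $b\ell$ sites, each starting on a plate. Each horizontal $b\times b$ layer of a rod has one corner on a spine.

The amplitude of the supporting structure might cancel that of the rods. To deal with this we form two aggregates,

$$X_1=2\Gamma+\{0,e_1,e_2,e_3\},\qquad X_2=X_1\cup(2V+e_1+e_2),\tag{3.13}$$

where $e_1,e_2,e_3$ are the coordinate vectors. The set $X_1$ is connected because $\Gamma$ is. Each added site $2v+e_1+e_2$ touches $2v+e_1\in X_1$, so $X_2$ is connected too.

Sites of $X_1$ have at most one odd coordinate, and the added sites have two. The union in (3.13) is therefore disjoint, and

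$$|\widehat X_2(k)-\widehat X_1(k)|=|\widehat V(2k)|.\tag{3.14}$$

### (3.e) *Verification of the Mass Law.*

We claim that a dyadic cube of side $2^j$, $0\le j\le m$, contains $\lesssim2^{jD}$ points of $\Gamma$. If the cube meets $P$, it contains exactly $4^j2^{\lfloor js\rfloor}\asymp2^{jD}$ points of $P$. It contains at most $2^j$ points of the pillar. If $j\le a$, it contains at most $2^{jD}$ points of the rods and at most $2^j$ points of the spines.

Now let $2^j=br$ with $1<r\le R$. The cube contains no more spine points than rod points, since each $b\times b\times b$ cell met by a spine has $b$ spine points and at least $b^2$ rod points. We count the rod points using (3.11) and $L=\ell^{1-s}$. For $r\le\ell$ their number is

$$\lesssim\Big(1+\frac{r^2}L\Big)\,b^2\cdot b^sr=b^D\Big[r+r^D(r/\ell)^{1-s}\Big]\le2(br)^D .$$

For $r\ge\ell$ we have $r^2\ge L$, and their number is

$$\lesssim\frac{r^2}L\,b^2\cdot b^s\ell\,(r/\ell)^s=(br)^D .$$

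This proves the claim.

A ball of radius $r\ge1/2$ is covered by a bounded number of dyadic cubes of comparable side, and all of $\Gamma$ lies in one cube of side $2^m$. Hence $X_1$ and $X_2$ satisfy (1.3). Both contain $2P$ and lie in $[0,2^{m+1})^3$, so for both

$$N\asymp|P|\asymp(bR)^D,\qquad\xi\asymp bR,\qquad q\xi\asymp R.\tag{3.15}$$

To check (1.4), let $4\le r\le\xi$ and $j=\lfloor\log_2(r/4)\rfloor$. Then $0\le j\le m$, because $\xi<4\cdot2^m$. Every point of $P$ shares its dyadic cube of side $2^j$ with $\asymp2^{jD}$ points of $P$. After dilation by $2$, these points are within $2\sqrt3\cdot2^j<r$ of it. Thus

$$N(r)\gtrsim\frac{|P|}N\,2^{jD}\gtrsim r^D .$$

For $r<4$ it suffices that $N(r)\ge1$.

So, for every $\tau$, both $X_1$ and $X_2$ are $(D,C)$-aggregates, with $C$ depending only on $D$.

### (3.f) *Calculation of the Structure Factor.*

Write $u=(u',t)$ with $u'=\sqrt{1-t^2}\,(\cos\psi,\sin\psi)$. The average over directions is then $(4\pi)^{-1}\int d\psi\,dt$. We keep only the equatorial band $|t|\le1/\ell$.

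Each height in $H_V$ is uniquely of the form $z_0+b\ell z_1$, with

$$z_0\in H_0=H_V\cap[0,b\ell),\qquad z_1\in H_1=(b\ell)^{-1}\mathrm{bin}\big(J\cap[a+h,m)\big).$$

These sets have sizes $|H_0|\asymp b^s\ell$ and $|H_1|\asymp\ell^s$. The amplitude of the rods factorizes:

$$\widehat V(2qu)=f(u)\,\widehat H_1(\kappa\ell t)\,\widehat Y(\kappa u'),\qquad f(u)=\sum_{y\in\{0,\dots,b-1\}^2}\ \sum_{z_0\in H_0}e^{2iq(u'\cdot y+tz_0)}.\tag{3.16}$$

We estimate the three factors in turn.

*One rod.* In the band, every phase in $f$ is at most $2q(\sqrt2\,b+b)<3\kappa<1$ in absolute value. Each term therefore has real part greater than $1/2$, and

$$|f(u)|\gtrsim b^D\ell.\tag{3.17}$$

*The stacking.* The Fourier transform of $(1-|v|)_+$ is non-negative and equals $1$ at the origin. Keeping only the diagonal terms of $|\widehat H_1|^2$ gives

$$\int_{|t|\le1/\ell}|\widehat H_1(\kappa\ell t)|^2dt\ge\frac1\ell\int_{-1}^1(1-|v|)\,|\widehat H_1(\kappa v)|^2dv\ge\frac{|H_1|}\ell\gtrsim\frac1L.\tag{3.18}$$

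*The planar arrangement.* Fix $t$ in the band, so that $t^2\le1/R$. Let $\omega$ be a unit vector with polar angle $\psi_\omega$. If $|\psi-\psi_\omega|\le1/R$, then $|u'-\omega|\le t^2+1/R\le2/R$. By (3.5), on this arc

$$\mathcal F_{R/2}(\kappa u'-\kappa\omega)\ge(R/4)^2 .$$

The square of the sum (3.9) is at least the sum of the squares of its terms. Keeping the terms with $|\omega|=1$ and integrating each over its own arc, we get

$$\int_0^{2\pi}|\widehat p(\kappa u')|^2d\psi\ge\frac{c_1^2}{L^2}\,G\,\Big(\frac R4\Big)^4\frac2R\gtrsim\frac{GR^3}{L^2},\tag{3.19}$$

uniformly in the band.

Only the factor $\widehat Y$ in (3.16) depends on $\tau$. Combining (3.10) with (3.17)–(3.19), we find a value of $\tau$ for which

$$\big\langle|\widehat V(2qu)|^2\big\rangle\gtrsim b^{2D}\ell^2\cdot\frac1L\cdot\frac{GR^3}{L^2}=b^{2D}\,G\,R^{(3D-1)/2}.\tag{3.20}$$

By (3.14) and the triangle inequality, at least one of $\langle|\widehat X_1(qu)|^2\rangle$ and $\langle|\widehat X_2(qu)|^2\rangle$ is at least a quarter of the left side of (3.20). We divide by $N\asymp(bR)^D$. The corresponding aggregate has

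$$S(q)\gtrsim b^D\,G\,R^{(D-1)/2}.\tag{3.21}$$

This is Knapp's value multiplied by $G$.

### (3.g) *The Excess and the Decay Exponent.*

We insert (3.3) and $b\asymp1/(qr_o)$ in (3.21), and use (3.15). The condition $q\le1/(2\rho)$ reads $qr_o\le1/288$. The number $R$ does not depend on $q$, and it tends to infinity as $\delta\to0$. We have proved the following.

**Theorem.** *For every $2\le D<3$ there are constants $c,C>0$ and a sequence $R_j\to\infty$ with the following property. For every $j$ and every $q$ with $0<qr_o\le1/288$, there is a $(D,C)$-aggregate with $q\xi\asymp R_j$ and*

$$S(q)\ \ge\ c\,(qr_o)^{-D}\,(q\xi)^{\frac{D-1}2+0.007\,(3-D)}.\tag{3.22}$$

We now compare (3.22) with (2.4) and let $j\to\infty$.

**Corollary.** *For the sphere in $\mathbb R^3$,*

$$\beta(D)\le\frac{D+1}2-0.007\,(3-D)\qquad(2\le D<3).\tag{3.23}$$

*Moreover, $\beta(D)<(D+1)/2$ for all $1.986<D<3$.*

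For the last statement, note that $c_D(\mu)\lesssim c_2(\mu)$ when $D\le2$ and $\mu$ is supported in the unit ball. Hence $\beta(D)\le\beta(2)\le1.493$, which is less than $(D+1)/2$ when $D>1.986$.

As an example take $D=2$, and suppose that the dimension is estimated from the slope of $\ln S$ against $\ln q$ between $1/\xi$ and $q$. By (1.2), $S(1/\xi)\asymp N$. As $q\xi\to\infty$, an excess of Knapp's size gives an apparent dimension $1.5$, while our aggregates give at most $1.493$. By (2.4) and (2.5), no family of $(2,C)$-aggregates gives less than $4/3$.

The effect does not depend on the local packing, which is what large-angle scattering measures. Moving every centre by a distance $\lesssim r_o$ changes $\widehat X(qu)$ by $\lesssim Nqr_o$. It therefore changes $\sqrt{E(q)}$ by $\lesssim qr_o(q\xi)^{D/2}$, which tends to zero when $qr_o\to0$ with $j$ fixed.

## 4. Conclusions.

The fractal mass law implies the small-angle law $S(q)\asymp(qr_o)^{-D}$ in the averaged form (2.1). At a single wave number deep inside the fractal range, a connected aggregate of hard spheres with $2\le D<3$ can exceed that law by a larger power of $q\xi$ than Knapp's example gives. This lowers the known upper bound in Mattila's problem in three dimensions to (3.23).

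The exact value of $\beta(D)$ remains open, since (3.23) closes only about 4% of the gap in (2.5). The construction also has limits. The aggregates are designed rather than grown, and the gain appears along a sequence of sizes far beyond those of experiments. The lower mass law (1.4) holds on average over the monomers, as measured by $g(r)$, and is not claimed around each monomer separately.

Any larger $\theta$ in the Lemma replaces $0.007$ by $\theta/2$. Optimized parameters for Sawin's criterion are reported$^{[20]}$ to give $\theta=0.0152$ and, with more primes, $\theta=0.031$. We have not checked these values and do not use them.

## APPENDIX

We prove the Lemma of (3.a) from the following results of Sawin.$^{[16]}$ They are contained in his Lemmas 8, 9 and 12, combined as in the proofs of his Proposition 10 and Theorem 1.

*There are constants $c_0>0$ and $B,U>1$, and CM fields $K$ of arbitrarily large degree $2d$, with the following property. Let $F$ be the totally real subfield of $K$ of degree $d$. There are a fractional ideal $I$ of $K$ and a non-zero $\alpha\in N_{K/F}(I)$ such that*

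$$\#\big(N_{K/F}(I)/(\alpha)\big)=B^{2d},\qquad\#\{\gamma\in I:\gamma\bar\gamma=\alpha\}\ge c_0U^{2d}.\tag{A.1}$$

*The constants satisfy, for $\rho=72$,*

$$\frac{\ln[(1-1/\rho)U]}{\ln(2\rho B+1)}=0.014114\ldots\tag{A.2}$$

In Sawin's notation, $c_0=1/(8\lambda^2)$ and

$$B=\prod_pp^{k(p)/(2e(p))},\qquad U^2=\frac{2\pi}{\mathrm e\sqrt\lambda\,\ln\lambda}\prod_p(k(p)+1)^{1/(2e(p))},$$

with the products over $p\in S_{\mathbb Q}$. The ratio (A.2) is the exponent of his Proposition 10.

Choose an embedding $\gamma\mapsto\gamma_v\in\mathbb C$ for each of the $d$ infinite places of $K$. The map $\gamma\mapsto(\gamma_v/\sqrt{|\alpha_v|})_v$ takes $I$ onto a lattice $\Lambda$ of full rank in $\mathbb C^d$. For $\gamma\neq0$, the product formula (Lemma 3 of Ref. 16) gives

$$\prod_v\frac{|\gamma_v|^2}{|\alpha_v|}=\frac{\#(I/(\gamma))}{B^{2d}}\ge B^{-2d}.$$

Thus

$$\prod_{v=1}^d|x_v|\ge B^{-d}\qquad(x\in\Lambda,\ x\ne0).\tag{A.3}$$

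By (A.1), the set $\Omega$ of vectors of $\Lambda$ with all $|x_v|=1$ has at least $c_0U^{2d}$ elements.

Let $W=\{x\in\mathbb C^d:|x_v|\le\rho\text{ for all }v\}$. For $\zeta\in\mathbb C^d$ put $\Lambda_\zeta=(\Lambda+\zeta)\cap W$. We take for $A\subset\mathbb C=\mathbb R^2$ the set of first coordinates of the points of $\Lambda_\zeta$, with $\zeta$ chosen below.

*Separation.* If $x\ne y$ belong to $\Lambda_\zeta$, then $|x_v-y_v|\le2\rho$ for all $v$. By (A.3),

$$|x_1-y_1|\ge B^{-d}(2\rho)^{-(d-1)}\ge\delta,\qquad\text{where }\ \delta=(2\rho B+1)^{-d}.$$

In particular $|A|=|\Lambda_\zeta|$. Also $\delta\to0$ as $d\to\infty$.

*Repeated differences.* When a disc of radius $\rho$ is shifted by a unit vector, each chord parallel to the shift loses a length at most $1$. The uncovered area is therefore at most $2\rho$, which is less than a fraction $1/\rho$ of the disc. Consequently

$$\mathrm{vol}\big(W\cap(W+x)\big)\ge(1-1/\rho)^d\,\mathrm{vol}\,W\qquad(x\in\Omega).$$

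Let $\Pi_\zeta$ be the number of ordered pairs in $\Lambda_\zeta$ whose difference lies in $\Omega$. Averaged over $\zeta$ in a fundamental cell of $\Lambda$, the number of points of $\Lambda+\zeta$ in a region equals the volume of the region divided by that of the cell. The mean of

$$\Pi_\zeta-|\Omega|\,(1-1/\rho)^d\,|\Lambda_\zeta|$$

is thus non-negative. This quantity vanishes when $\Lambda_\zeta$ is empty, and $\Lambda_\zeta$ is non-empty for a set of $\zeta$ of positive measure. So the quantity is non-negative for some $\zeta$ with $\Lambda_\zeta\ne\emptyset$. We fix such a $\zeta$. This averaging step follows Lemma 2 of Ref. 16.

By (A.3), the first coordinates $x_1$ of the vectors $x\in\Omega$ are distinct unit vectors, and $\sum_{x\in\Omega}\nu(x_1)\ge\Pi_\zeta$. The Cauchy–Schwarz inequality and (A.2) now give

$$G\ge\frac1{|\Omega|}\Big(\frac{\Pi_\zeta}{|A|}\Big)^2\ge|\Omega|\,(1-1/\rho)^{2d}\ge c_0\big[(1-1/\rho)U\big]^{2d}\ge c_0\,\delta^{-2\theta},$$

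with $\theta=0.014$. This proves the Lemma.
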